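\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\DD{{\mathbb D}}
\def\g{{\mathfrak g}}
\def\n{{\mathfrak n}}
\def\NL{{\rm NL}}
\def\HL{{\rm HL}}
\def\Aut{{\rm Aut}}
\def\End{{\rm End}}
\def\bS{\overline{S}}
\def\tS{\widetilde{S}}
\def\tD{\widetilde{D}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\begin{document}

\title[Noether--Lefschetz Loci]{The Kodaira Dimension of Noether--Lefschetz Loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the components of the Noether--Lefschetz locus in the moduli space of surfaces of degree $d\geq 4$ in $\PP^3$ are of general type and satisfy the Green--Griffiths--Lang conjecture, apart from those lying in one proper Zariski closed subset. We obtain the same result for the Hodge locus of any polarized integral variation of Hodge structure with immersive period map and simple monodromy algebra.
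\end{abstract}
\maketitle

\section{Introduction}

Noether--Lefschetz loci are among the oldest examples of special subvarieties of a moduli space. Let $M_d$ be the moduli space of smooth complex surfaces of degree $d\geq 4$ in $\PP^3$, and let $\NL_d\subset M_d$ be the locus where the Picard number exceeds one. It has countably many irreducible components, each of dimension at least $2d^2-14$. Ciliberto, Harris and Miranda showed in \cite{CHM} that it is dense. Baldi, Klingler and Ullmo showed in \cite{BKU2} that the components of excess dimension are not Zariski dense.

The birational type of such loci is well understood when they are Shimura varieties. Modular forms then show that the loci of large discriminant tend to be of general type, see \cite{GHS,TV,Ma}. For $d\geq 5$ the period domain is not Hermitian symmetric and these modular forms are not available. Hodge theory gives positivity of the logarithmic canonical class \cite{Z}, but this does not distinguish a component from the unirational variety $M_d$. As far as we know, no component of $\NL_d$ with $d\geq 5$ was known to be of general type. We show here that all components outside a proper closed subset are.

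To state the result, fix an integer $b\geq 1$. We say that an irreducible variety $Y$ of positive dimension has \emph{property} $(H_b)$ if a smooth projective model $\overline{Y}$ satisfies the following conditions:
\begin{enumerate}
\item[i)] $\overline{Y}$ is of general type;
\item[ii)] no holomorphic map $\CC\to\overline{Y}$ has Zariski dense image;
\item[iii)] if $\overline{Y}$ is a curve, then its genus is larger than $b$.
\end{enumerate}

\begin{theorem}\label{main}
For $d\geq 4$ and $b\geq 1$ there is a Zariski closed subset $Z\subsetneq M_d$ such that every irreducible subvariety of positive dimension that lies in $\NL_d$ but not in $Z$ has property $(H_b)$.
\end{theorem}

Thus the components of general type are Zariski dense in $M_d$ and the others are not. Since the theorem covers all subvarieties, every component not contained in $Z$ satisfies the Green--Griffiths--Lang conjecture, and the one set $Z$, together with the boundary, serves as exceptional set for all of them. Part iii) implies that the non-isotrivial surfaces of geometric Picard number larger than one, over all complex function fields of genus at most $b$, have their moduli in $Z$.

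Theorem \ref{main} follows from a general statement. Let $V$ be a polarized integral variation of Hodge structure on a smooth connected quasi-projective variety $S$. Its \emph{Hodge locus} $\HL$ is the set of points where $V$ has more rational Hodge tensors than at a very general point. Its \emph{monodromy algebra} $\g$ is the Lie algebra over $\QQ$ of the Zariski closure of the monodromy group.

\begin{theorem}\label{general}
Assume that the period map of $V$ is an immersion and that $\g$ is simple over $\QQ$. For every $b\geq1$ there is a Zariski closed subset $Z$ of $S$, contained in $\HL$, such that every irreducible subvariety of positive dimension that lies in $\HL$ but not in $Z$ has property $(H_b)$. In particular, all but finitely many of the maximal irreducible subvarieties of $\HL$ of positive dimension are of general type.
\end{theorem}

By \cite{BKU1} this is of interest mainly for variations of level one or two, where the Hodge locus can be dense. We do not determine $Z$ explicitly. For $d\geq5$ we also do not claim that $Z$ contains only finitely many components of $\NL_d$.

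The proof consists in lifting all these subvarieties, birationally, to finitely many covers of $S$. For $\dim S=1$ such covers were studied by Cadoret and Tamagawa \cite{CT}, and the group theory in Section \ref{sec:fix} is modelled on their work. Brunebarbe \cite{Br} proved hyperbolicity results in any dimension for covers given by full level structures. A Hodge locus need not lift to those, so we have to allow covers that are unramified over part of the boundary. We show that this part is small, and we remove it by a dimension count of the kind used by Tai \cite{T}. The last step, multiplying a negatively curved metric by the norm of a cusp form, is due to Nadel \cite{N}; see also \cite{RT}.

\section{The Monodromy Algebra}\label{sec:mon}

Until the end of the proof of Theorem \ref{general} we keep its hypotheses. Subvarieties are irreducible. For a subvariety $Y\subset S$ we write $\g_Y\subset \g$ for the monodromy algebra of the restriction of $V$ to $Y^{\rm reg}$. It is defined up to conjugation and does not change if we shrink $Y$. The Higgs field of $V$ is denoted by $\theta$; our hypothesis says that $\theta(\xi)\neq0$ for every non-zero tangent vector $\xi$.

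We use the following facts, valid for every polarized integral variation on a smooth quasi-projective base.
\begin{enumerate}
\item[(a)] The Hodge locus is a countable union of proper closed subvarieties \cite{CDK}.
\item[(b)] The connected algebraic monodromy group $G^0$ is semisimple. At a point outside the Hodge locus it is a normal subgroup of the Mumford--Tate group \cite{A}.
\item[(c)] The Hodge components of a global flat tensor are flat \cite[Thm.\ 7.22]{Sch}.
\end{enumerate}
By (c), applied on a finite cover, $\theta(\xi)$ kills all tensors invariant under $G^0$. Since $G^0$ is reductive, this gives $\theta(\xi)\in\g\otimes\CC$. The same holds on $Y^{\rm reg}$, and therefore
\begin{equation}\label{nonzero}
\g_Y\neq 0 \quad\text{if } \dim Y>0 .
\end{equation}

\begin{lemma}\label{hodge}
A subvariety $Y$ of positive dimension lies in $\HL$ if and only if $\g_Y\neq\g$.
\end{lemma}

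\begin{proof}
Let $y$ be a very general point of $Y$. By (b) the Hodge tensors at $y$ are killed by $\g_Y$. If $\g_Y=\g$, they extend to flat tensors on a finite cover of $S$, which are Hodge everywhere by (c). Hence $y\notin\HL$.

Conversely, if $Y\not\subset\HL$, then $y\notin \HL$ by (a). The Mumford--Tate group at $y$ then contains $G^0$ and normalizes $\g_Y$. So $\g_Y$ is an ideal of $\g$, and it equals $\g$ by \eqref{nonzero}.
\end{proof}

By (b) the algebra $\g$ defines a subvariation of $\End(V_\QQ)$, with lattice $\g\cap\End(V_\ZZ)$. Its Higgs field is ${\rm ad}\,\theta$, so its period map is again an immersion. \emph{In Sections \ref{sec:class}--\ref{sec:can} we replace $V$ by this adjoint variation.} The monodromy group is then a subgroup $\Gamma\subset\Aut(\g)$ whose Zariski closure contains the identity component.

We fix a prime $\ell$ and put $\g_\ell=\g\otimes\QQ_\ell$. The $\ell$-adic Lie group $\Aut(\g_\ell)$ has Lie algebra $\g_\ell$. Let $\Pi$ be the closure of $\Gamma$ in it.

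\begin{lemma}\label{open}
The group $\Pi$ is compact and open. If $\g_Y\neq\g$, then the closure of the monodromy group of $Y^{\rm reg}$ is not open.
\end{lemma}

\begin{proof}
As $\Gamma$ preserves a lattice, $\Pi$ is compact. Its Lie algebra $\n$ is stable under $\Gamma$, hence is an ideal of $\g_\ell$. The image of $\Pi$ in $\Aut(\g_\ell/\n)$ is compact with zero Lie algebra, so it is finite. By Zariski density $\g_\ell$ acts trivially on $\g_\ell/\n$, and thus $\n=\g_\ell$. The group in the second statement lies in an algebraic subgroup of smaller dimension.
\end{proof}

\section{The Hodge Class}\label{sec:class}

Let $n=\dim S>0$, and let $\bS$ be a smooth projective compactification whose boundary $D$ has simple normal crossings. We write $\DD$ for the unit disc and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Let $\omega$ be the Chern form of the line bundle $\bigotimes_p\det F^p$ with its Hodge metric. By Griffiths' curvature formula \cite{G2}, $\omega$ is a constant multiple of the K\"ahler metric $|\theta(\xi)|^2$. The next lemma is standard, cf.\ \cite{Z}.

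\begin{lemma}\label{ricci}
There is a constant $c>0$ with the following property. If $f:\DD^m\to S$ is a holomorphic immersion and $v$ is the density of $f^*\omega^m$ with respect to the Euclidean volume form, then $dd^c\log v\geq c\, f^*\omega$.
\end{lemma}

\begin{proof}
The Higgs field embeds the tangent bundle in $\End({\rm Gr}_F V)$. We have $[\theta(\xi),\theta(\eta)]=0$, and curvature decreases in subbundles. So the curvature formula gives
$$
R(\xi,\bar\xi,\eta,\bar\eta)\leq -\big|[\theta(\xi)^*,\theta(\eta)]\big|^2 .
$$
A normal nilpotent matrix is zero. By compactness, $|[\nu^*,\nu]|\geq c_0|\nu|^2$ for all nilpotent matrices $\nu$ of the given size, with $c_0>0$. Now sum over an orthonormal basis of vectors $\eta$ that contains $\xi/|\xi|$.
\end{proof}

We need three facts about the behaviour at the boundary.
\begin{enumerate}
\item[(d)] For a holomorphic map $f:\DD^*\times\DD^{m-1}\to S$ the form $f^*\omega$ is bounded by a multiple of the Poincar\'e metric. This follows from the case $m=1$ of Lemma \ref{ricci} and the Schwarz lemma.
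\item[(e)] If $f^*V$ has trivial monodromy, its period map extends to $\DD^m$ \cite[Thm.\ 9.5]{G2}. In that case $f^*\omega$ is locally bounded on $\DD^m$.
\item[(f)] A positive power of $\bigotimes_p\det F^p$ extends to a line bundle on $\bS$ whose local generators $\sigma$ satisfy $\|\sigma\|^{\pm1}\leq C\,|\log|t_1\cdots t_r||^{C}$, where $t_1\cdots t_r$ is a local equation of $D$.
\end{enumerate}
For unipotent local monodromy, (f) is the nilpotent orbit theorem together with the norm estimates of \cite{Sch,CKS}. In general the local monodromy is quasi-unipotent, and a power of the extension descends from a local cover obtained by taking roots of the $t_i$.

Let $\lambda$ be the $\QQ$-line bundle on $\bS$ that extends $\bigotimes_p\det F^p$ in this way. By (f), the extension of $\omega$ by zero is a closed positive current representing $\lambda$, and $\lambda\cdot \overline{Y}=\int_Y\omega$ for every closed curve $Y\subset S$. We shall use the following consequence of \cite[Thm.\ 1.2]{Bo} twice.
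\begin{enumerate}
\item[(g)] A line bundle on a projective manifold is big if it has a singular metric whose curvature current is positive, and is smooth and strictly positive on some non-empty open set.
\end{enumerate}
In particular $\lambda$ is big. We choose an integer $q>0$ such that $q\lambda$ is a line bundle and
\begin{equation}\label{kodaira}
q\lambda\sim A+D+E,
\end{equation}
with $A$ ample and $E$ effective. Finally, we fix an integer
\begin{equation}\label{M}
M\geq 3q/c .
\end{equation}

\section{A Fixed Point Result}\label{sec:fix}

In this section we only use that $\Pi$ is a compact open subgroup of $\Aut(\g_\ell)$ containing $\Gamma$. Let $\mu$ be its Haar measure of mass one. For $\gamma\in\Gamma$ and a closed subgroup $H\subset\Pi$ we put
$$
\phi(\gamma,H)=\mu\{x\in\Pi: x^{-1}\gamma x\in H\}.
$$
If $H$ is open, this is the proportion of points of $\Pi/H$ fixed by $\gamma$.

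\begin{lemma}\label{null}
If $\gamma\neq1$ and $H$ is not open, then $\phi(\gamma,H)=0$.
\end{lemma}

\begin{proof}
The group $H$ is a closed analytic submanifold of $\Pi$. So the set in the definition of $\phi$ is locally the zero set of analytic functions. If it has positive measure, it therefore contains a coset $x\Omega$ of an open subgroup $\Omega$.

Put $\delta=x^{-1}\gamma x$. The elements $y^{-1}\delta y$ with $y\in\Omega$ topologically generate a subgroup of $H$ that is normalized by $\Omega$. Its Lie algebra $\n$ is thus an ideal of $\g_\ell$, and $\n\neq\g_\ell$ because $H$ is not open. Differentiating $y\mapsto \delta^{-1}y^{-1}\delta y$ at $y=1$ shows that $\n$ contains $(1-\delta^{-1})\g_\ell$. Hence the proper ideal $x(\n)$ contains $(\gamma-1)\g$. But this is a non-zero subspace of the simple algebra $\g$, so it generates $\g$ as an ideal. This is a contradiction.
\end{proof}

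\begin{proposition}\label{finite}
Let $\Sigma\subset\Gamma-\{1\}$ be finite and let $\epsilon>0$. There are finitely many open subgroups $U_1,\ldots,U_r$ of $\Pi$ such that
\begin{enumerate}
\item[i)] $\phi(\gamma,U_i)\leq\epsilon$ for all $\gamma\in\Sigma$ and all $i$;
\item[ii)] every closed subgroup of $\Pi$ that is not open lies in some $U_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Pi_1\supset\Pi_2\supset\cdots$ be open normal subgroups with trivial intersection. Only finitely many subgroups contain a given $\Pi_k$. It therefore suffices to find one $k$ with $\phi(\gamma,H\Pi_k)\leq\epsilon$ for all $\gamma\in\Sigma$ and all closed non-open $H$.

Suppose there is none. Then for some $\gamma\in \Sigma$ and infinitely many $k$ we have closed non-open subgroups $H_k$ with $\phi(\gamma,H_k\Pi_k)>\epsilon$. By a diagonal argument we may assume that, for each $m$, the group $H_k\Pi_m$ equals a fixed group $K_m$ for large $k$. Then $K_{m+1}\Pi_m=K_m$, so $H=\bigcap_m K_m$ satisfies $H\Pi_m=K_m$.

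We have $\phi(\gamma,K_m)>\epsilon$ for all $m$, hence $\phi(\gamma,H)\geq\epsilon$. By Lemma \ref{null} the group $H$ is open. The Frattini subgroup of a compact $\ell$-adic Lie group is open \cite[\S10.6]{Se}, so that of $H$ contains some $\Pi_m$. For large $k$ we now have $H_k\Pi_m=H$, which forces $H_k=H$. This is impossible, as $H_k$ is not open.
\end{proof}

\section{Boundary Divisors of Small Ramification Index}\label{sec:bdry}

By an \emph{arc} in a compactification of $S$, or of a cover of $S$, we mean a holomorphic map from $\DD$ for which the inverse image of the boundary is $\{0\}$. Its \emph{monodromy} is the conjugacy class in $\Gamma$ of a loop around $0$. If the boundary has simple normal crossings, the \emph{contact order} of an arc is its intersection multiplicity with the reduced boundary.

\begin{lemma}\label{blowup}
There is a smooth projective compactification $\tS\to\bS$ of $S$, with simple normal crossing boundary $\tD$, such that every arc in $\bS$ of contact order at most $M$ lifts to an arc of contact order at most $M$ that meets $\tD$ in a smooth point.
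\end{lemma}

\begin{proof}
Blow up the intersection of two boundary components. The new reduced boundary is the total transform of the old one minus the exceptional divisor. So the contact order drops for arcs through the centre, and it is unchanged for the other arcs. Doing this successively for the strict transforms of all pairs of components lowers the contact order of every arc through a singular point of the boundary. Repeat this procedure $M$ times.
\end{proof}

Write $\tD=\sum_j D_j$, and let $\gamma_j\in\Gamma$ be the monodromy of a meridian of $D_j$. We put
$$
\Sigma=\{\gamma_j^e : 1\leq e\leq M,\ \gamma_j^e\neq1\}.
$$
We denote the pull back of $A$ to $\tS$ again by $A$. Choose an ample divisor $L$ on $\tS$ such that $L-eA+iD_j$ is globally generated for all $j$ and all $1\leq e\leq M$, $0\leq i\leq M$. Then choose $\epsilon>0$ with
\begin{equation}\label{eps}
n\,M^2\,\epsilon\; (L^{n-1}\cdot\tD)<A^n .
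\end{equation}
We call an open subgroup $U\subset\Pi$ \emph{good} if $\phi(\gamma,U)\leq\epsilon$ for all $\gamma\in\Sigma$. Note that $\Sigma$ and $\epsilon$ were chosen before $U$.

Let $U$ be good and put $N=[\Pi:U]$. The transitive $\Gamma$-set $\Pi/U$ defines a connected \'etale cover $S_U\to S$ of degree $N$. Let $\pi:X\to\tS$ be the normalization of $\tS$ in $S_U$, and let $\rho:X\to\bS$ be the induced map.

Locally over $\tS$, each connected component of $X$ is a quotient of a cover given by roots of the boundary coordinates. This has two consequences. First, distinct prime divisors of $X$ over the same $D_j$ are disjoint. Second, the points of $X$ over a smooth point of $\tD$ on $D_j$ correspond to the cycles of $\gamma_j$ on $\Pi/U$. At such a point $X$ is smooth and $\pi$ has the form $(t,z)\mapsto(t^e,z)$, with $e$ the length of the cycle.

Let $\Delta$ be the sum of the prime divisors $G\subset X$ that lie over some $D_j$ and whose ramification index $e$ satisfies $e\leq M$ and $\gamma_j^e\neq1$. A cycle of length $e$ consists of fixed points of $\gamma_j^e$. Since $U$ is good, we obtain
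\begin{equation}\label{push}
\pi_*\Delta\leq M\epsilon N\,\tD .
\end{equation}

\begin{lemma}\label{count}
For large $k$ there is a non-zero section of $k\,\pi^*A$ vanishing to order at least $kM$ along every component of $\Delta$.
\end{lemma}

\begin{proof}
Let $G$ be a component of $\Delta$ over $D_j$, with ramification index $e$, and let $t_j$ be the pull back of the canonical section of ${\mathcal O}(D_j)$. Let $W_i\subset H^0(X,k\pi^*A)$ be the space of sections of order at least $i$ along $G$.

Suppose that $0\leq i<kM$ and that there is a section $s_0\in W_i-W_{i+1}$. For $s\in W_i$ the quotient $s\,s_0^{e-1}/t_j^{\,i}$ is regular near $G$, because $X$ is normal and the other divisors over $D_j$ do not meet $G$. Restricting it to $G$ gives an injective linear map
$$
W_i/W_{i+1}\longrightarrow H^0\big(G,\pi^*(keA-iD_j)\big).
$$
By the choice of $L$, the divisor $kL-keA+iD_j$ is a sum of $k$ globally generated divisors. Therefore $\dim W_i/W_{i+1}\leq h^0(G,k\pi^*L)$.

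We sum over $i$ and $G$ and use \eqref{push}. The number of conditions imposed is at most
$$
kM\sum_G h^0(G,k\pi^*L)\leq \frac{M^2\epsilon N\,(L^{n-1}\cdot\tD)}{(n-1)!}\,k^n+O(k^{n-1}).
$$
On the other hand, $h^0(X,k\pi^*A)=NA^nk^n/n!+O(k^{n-1})$, since $\pi^*A$ is nef. By \eqref{eps} this is the larger number when $k$ is large.
\end{proof}

\begin{proposition}\label{form}
For a good subgroup $U$ there are $k>0$ and a non-zero section $F$ of $kq\,\rho^*\lambda$ such that
\begin{enumerate}
\item[i)] ${\rm div}(F)\geq k\,\rho^*(D+E)$;
\item[ii)] $F$ vanishes to order at least $kM$ along every arc in $X$ with non-trivial monodromy.
\end{enumerate}
\end{proposition}

\begin{proof}
Using \eqref{kodaira}, we define $F$ as the product of the section of Lemma \ref{count} and the canonical section of $k\rho^*(D+E)$. This gives i). It also gives ii) for the arcs whose image in $\bS$ has contact order larger than $M$.

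Consider any other arc with non-trivial monodromy. By Lemma \ref{blowup}, its image in $\tS$ meets some $D_j$ in a smooth point of $\tD$, with multiplicity $m\leq M$. Its monodromy is the class of $\gamma_j^m$, so $\gamma_j^m\neq1$. The arc meets a prime divisor $G$ over $D_j$ in a smooth point of $X$, and the ramification index $e$ of $G$ divides $m$. Hence $e\leq M$ and $\gamma_j^e\neq1$. So $G$ is a component of $\Delta$, and ii) follows from Lemma \ref{count}.
\end{proof}
\section{The Canonical Class of a Subvariety}\label{sec:can}

We keep $U$, $X$ and $F$, and we write $\omega$ also for its pull back to $S_U$. On $S_U$ we consider the continuous function
$$
\varphi=\|F\|^{c/(kq)} .
$$
It is bounded, by (f) and Proposition \ref{form} i). Where $F\neq0$ it satisfies
\begin{equation}\label{weight}
dd^c\log\varphi=-\tfrac{c}{2}\,\omega .
\end{equation}

\begin{lemma}\label{extend}
Let $Y$ be a connected complex manifold of dimension $m>0$. Let $f:Y\to X$ be a holomorphic map that is an immersion at some point of $f^{-1}(S_U-\{F=0\})$, and put $Y^0=f^{-1}(S_U)$. In local coordinates on $Y$, let $e^u$ be the density of $f^*(\varphi\,\omega^m)$ on $Y^0$. Then $u$ extends across $Y-Y^0$ as a plurisubharmonic function, and $dd^cu\geq\frac{c}{2}f^*\omega$ on $Y^0$.
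\end{lemma}

\begin{proof}
On $Y^0$ the function $e^u$ is continuous, and its zero set is a proper analytic subset. Away from this set, Lemma \ref{ricci} and \eqref{weight} give the stated inequality. So $u$ is plurisubharmonic on $Y^0$.

The set $Y-Y^0$ is empty or a hypersurface. Plurisubharmonic functions extend across analytic sets of codimension two. It therefore suffices to bound $u$ from above near a smooth point of this hypersurface. Let $t$ be a local equation for it.

If the monodromy around $t=0$ is trivial, then $f^*\omega$ is bounded by (e), and so is $e^u$. Otherwise (d) shows that $f^*\omega^m$ has density $O(|t|^{-2})$. Proposition \ref{form} ii), applied to transversal discs, shows that $f^*F$ is divisible by $t^{kM}$. By (f) and \eqref{M} we then have
$$
f^*\varphi\leq C\,|t|^{cM/q}\,|\log|t||^{C}=O(|t|^2).
$$
So $e^u$ is bounded in this case too.
\end{proof}

\begin{proposition}\label{hyperbolic}
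Let $Y\subset S_U$ be a subvariety of positive dimension on which $F$ is not identically zero, and let $\overline{Y}$ be a smooth projective model with a morphism $f:\overline{Y}\to X$. Then $\overline{Y}$ is of general type and contains no Zariski dense entire curve. If $\overline{Y}$ is a curve of genus $g$, then
$$
\deg f^*\rho^*A\leq \frac{2q}{c}\,(2g-2).
$$
\end{proposition}

\begin{proof}
The functions $u$ of Lemma \ref{extend} are the local weights of a singular metric on the canonical bundle of $\overline{Y}$. Its curvature $dd^cu$ is a positive current, smooth and strictly positive on a dense open set. By (g) the canonical bundle is big.

For a curve we integrate and find
$$
2g-2\geq\frac{c}{2}\int_Y\omega=\frac{c}{2}\deg f^*\rho^*\lambda\geq\frac{c}{2q}\deg f^*\rho^*A .
$$
The last step uses \eqref{kodaira} and the fact that $Y$ does not map into $D\cup E$.

Suppose that $\CC\to\overline{Y}$ has Zariski dense image, and apply Lemma \ref{extend} to the composite map $\CC\to X$. As $\varphi$ is bounded, we get a subharmonic function $u\not\equiv-\infty$ on $\CC$ with $dd^cu\geq c'e^u\,i\,dz\wedge d\bar z$ for some $c'>0$. By the Ahlfors--Schwarz lemma \cite[\S3]{Dem}, the value of $e^u$ at the centre of a disc of radius $R$ is at most a constant times $R^{-2}$. Letting $R$ tend to infinity gives $e^u\equiv0$, a contradiction.
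\end{proof}

\section{The Proof of the Theorems}

\begin{lemma}\label{bounded}
For each $a$, the curves $Y\subset S$ with $\g_Y\neq\g$ whose closure in $\bS$ has $A$-degree at most $a$ are not Zariski dense in $S$.
\end{lemma}

\begin{proof}
Suppose they are dense. They define a subset of a Chow variety of finite type, and some irreducible component $T$ of its closure parametrizes a family that dominates $S$. The general member of this family is irreducible and reduced, since this holds on a dense subset of $T$.

After shrinking $T$ and the total space we obtain a smooth family ${\mathcal C}\to T$ of connected open curves that is a topological fibre bundle, together with a dominant morphism ${\mathcal C}\to S$. The fundamental group of a fibre has normal image in $\pi_1({\mathcal C})$, and the image of $\pi_1({\mathcal C})$ has finite index in $\pi_1(S)$. So the monodromy algebra of each fibre is an ideal of $\g$. It equals $\g$ by \eqref{nonzero}. This contradicts the density of our curves in $T$.
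\end{proof}

\begin{proposition}\label{nondense}
The subvarieties $Y\subset S$ of positive dimension with $\g_Y\neq\g$ that do not have property $(H_b)$ are not Zariski dense in $S$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{finite} with the set $\Sigma$ and the number $\epsilon$ of Section \ref{sec:bdry}. We get good subgroups $U_1,\ldots,U_r$, and for each of them a section $F_i$ as in Proposition \ref{form}. The images of the zero loci of the $F_i$ form a closed subset $Z_0\subsetneq S$.

Let $Y\not\subset Z_0$ have positive dimension and satisfy $\g_Y\neq\g$. By Lemma \ref{open}, the monodromy group of $Y^{\rm reg}$ lies in some $U_i$. So the cover $S_{U_i}\to S$ has a section over $Y^{\rm reg}$. Hence $Y$ is birational to a subvariety of $S_{U_i}$ on which $F_i$ is not identically zero. Proposition \ref{hyperbolic} gives conditions i) and ii) of $(H_b)$. If iii) fails, then $Y$ is a curve of degree at most $2q(2b-2)/c$, and these curves are not dense by Lemma \ref{bounded}.
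\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let ${\mathcal Y}$ be the set of subvarieties of $\HL$ of positive dimension that do not have property $(H_b)$, and let $Z$ be the Zariski closure of their union. We must show that $Z\subset\HL$.

Let $W$ be an irreducible component of $Z$. The members of ${\mathcal Y}$ contained in $W$ are dense in $W$, and by Lemma \ref{hodge} they satisfy $\g_Y\neq\g$. If $W\not\subset\HL$, the same lemma gives $\g_W=\g$. Then the restriction of $V$ to $W^{\rm reg}$ satisfies our hypotheses, and Proposition \ref{nondense} for $W^{\rm reg}$ yields a contradiction. So $Z\subset\HL$.

A maximal irreducible subvariety of $\HL$ that lies in $Z$ is then a component of $Z$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S\subset M_d$ be the dense open set of surfaces without non-trivial linear automorphisms. It is smooth and carries a universal family. Let $V$ be the variation given by the primitive second cohomology. Its period map is an immersion by the infinitesimal Torelli theorem \cite{G1}. The monodromy group is therefore infinite, and so it is Zariski dense in the orthogonal group \cite[Thm.\ 4.4.1]{Del}. As $V$ has rank at least $21$, the algebra $\g$ is simple.

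By the Noether--Lefschetz theorem, $\NL_d\cap S$ is contained in $\HL$. We take for $Z$ the union of $M_d-S$ and the set provided by Theorem \ref{general}.
\end{proof}

The same argument applies to the loci where the Mordell--Weil rank jumps, whose Noether--Lefschetz theory was developed by Cox \cite{C}.

\begin{corollary}
Let $h\ge2$ and $b\geq1$. The moduli space of elliptic surfaces over $\PP^1$ with a zero section and $\chi({\mathcal O})=h$ has a proper closed subset $Z$ with the following property: every subvariety of positive dimension, not contained in $Z$, whose members have a non-torsion section satisfies $(H_b)$.
\end{corollary}

\begin{proof}
On a dense smooth open subset $S$, the orthogonal complement $V$ of the fibre and the zero section is defined up to sign. So $\End(V)$ is a variation on $S$. After shrinking $S$ its period map is an immersion \cite{Sa}, and its monodromy algebra is the orthogonal algebra of a space of dimension $12h-4$ \cite{dJF}. A non-torsion section gives a non-zero Hodge class $v$ in $V$, hence a non-scalar Hodge endomorphism $v\otimes v$. So Theorem \ref{general} applies.
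\end{proof}

\section{A Check on the Hypotheses}

The exceptional set in Theorem \ref{main} cannot be empty, because the surfaces containing a line form a unirational component of $\NL_d$. The restriction to the Hodge locus is needed as well, since $M_d$ is unirational.

Nor can the simplicity of $\g$ be dropped from Theorem \ref{general}. Let $S\subset M_d$ be as above and let $B=\PP^1-\{0,1,\infty\}$. On $S\times B$ take the direct sum of $V$ and the symmetric square of the variation of the Legendre family. Its period map is an immersion. The products $Y\times B$, with $Y$ a component of $\NL_d\cap S$, lie in the Hodge locus and are Zariski dense, yet all of them are uniruled.

Finally, when the loci are divisors, only finitely many of them can lie in $Z$. This is the case for quartic surfaces and for cubic fourfolds. For the latter, Theorem \ref{general} says that all but finitely many of the divisors of special cubic fourfolds are of general type. This agrees with the result obtained in \cite{TV} by means of orthogonal modular forms.

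\end{document}
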